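\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{defin*}{Definition}
\newtheorem*{aff*}{Claim}
\newtheorem*{theobis*}{Theorem 1 bis}
\newtheorem{theoi}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gk}{\mathfrak{k}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\gu}{\mathfrak{u}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\nb}{\overline{\mathfrak{n}}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Ind}{\operatorname{Ind}}
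\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Finiteness properties of $S$-arithmetic groups]
{Finiteness properties of $S$-arithmetic groups by using simultaneous standard bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
H.~Abels determined in 1987 which $S$-arithmetic groups over number fields
are finitely presented. We determine, for every $m$, which of them are of
type $F_m$ or $FP_m$. The answer is a convexity condition on the weights of
the homology of a nilpotent Lie algebra. We obtain the same criterion for
all finitely generated soluble subgroups of $GL_n(\Q)$. The proof resembles, in
group rings, the use that R.~Bahloul made of a standard basis common to a
whole family of filtrations.
\end{abstract}

\maketitle

\section*{Introduction and statement of the main results}

Let $\Pi$ be a finite set of primes. For $p\in\Pi$, let $\gn_p$ be a finite
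dimensional nilpotent Lie algebra over $\Q_p$ on which $Q=\Z^d$ acts by
automorphisms. The Campbell--Hausdorff formula makes
$\gn=\bigoplus_p\gn_p$ into a locally compact group $N$. Put
\[G=N\rtimes Q,\qquad E=Q\otimes\R.\]
If $Q$ acts on a finite dimensional $\Q_p$-vector space $B$, each
eigencharacter $\lambda:Q\to\overline{\Q}_p^{\times}$ gives a linear form
$w=\log|\lambda|_p\in E^*$, called a \emph{weight} of $B$. The
corresponding decomposition $B=\bigoplus_wB_w$ is defined over $\Q_p$. For
$i\ge1$, let $W_i\subset E^*$ be the set of weights of the Lie algebra
homology $H_i(\gn):=\bigoplus_pH_i(\gn_p;\Q_p)$. We are interested in the
following condition:
\[(\star_m)\qquad
\begin{array}{l}
0\notin\conv\{w,v_1,\ldots,v_k\}\ \text{ for all } w\in W_i
\text{ and } v_1,\ldots,v_k\in W_1,\\
\text{whenever } i\ge1,\ k\ge0\text{ and } i+k\le m.
\end{array}\]

The groups $G$ come from the following problem: which $S$-arithmetic
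subgroups of linear algebraic groups over number fields are of type $F_m$,
or of type $FP_m$? In the reductive case all of them are, by A.~Borel and
J.-P.~Serre \cite{BS}. For an arbitrary algebraic group, M.~Kneser
\cite{Kn} reduced the cases $m=1,2$ to local questions. The case $m=2$ is
the subject of the monograph of H.~Abels \cite{Ab}, whose answer is
$(\star_2)$. Y.~Cornulier and R.~Tessera \cite{CT} extended this answer to
all the groups $G$ above. For general $m$, H.~Abels and A.~Tiemeyer
\cite{AT} introduced the analogues $C_m$ and $CP_m$ of $F_m$ and $FP_m$ for
locally compact groups, and A.~Tiemeyer \cite{Ti} proved a local-global
principle. What remained was to decide when $G$ is of type $C_m$ or $CP_m$.

To our knowledge, this has been open for every $m\ge3$. Metabelian groups
of finite rank, which correspond to abelian $N$, were treated by
H.~\AA berg \cite{Aa}. Partial results for soluble groups of finite rank
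can be found in \cite{Aa}, \cite{Me} and \cite[\S5]{KMN}. For non abelian
$N$, exact answers were obtained for subgroups of Borel groups, by means of
buildings, by H.~Abels and K.~S.~Brown \cite{AB}, S.~Witzel \cite{Wi} and
E.~Schesler \cite{Sch}. No building is available for a general $N$.

Our argument resembles the proof by R.~Bahloul \cite{Ba} of the existence of
Bernstein--Sato polynomials. There, a single standard basis serves for all
the filtrations in a cone of the Gr\"obner fan. A continuum of filtrations
is thus reduced to finitely many linear data, and one ends with an
annihilator which is a product indexed by the rays of the fan. We work
in the group ring $\Z N$, and no statement about
$\mathcal D$-modules is used. There are two steps.

\begin{description}
\item[Step 1]
We construct compact open subgroups $\Omega_r(u)$ of $N$, for $u\in E$ and
$r\ge1$. Gluing the sets $N/\Omega_r(u)$ over $E$ gives complexes
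$Y_1\to Y_2\to\cdots$, whose homology decides whether $G$ is of type
$CP_m$. Proceeding one variable at a time, we order the ``monomials'' of
$\Z N$ independently of $u$. Each of them is standard for
$\Z[N/\Omega_r(u)]$ either everywhere or on a set given by one linear
inequality in $u$.

For a subspace $V\subset E^*$, let $K_V$ be the subgroup of $N$ whose Lie
algebra is generated by the $\gn_w$ with $w\notin V$. These subgroups are
normal and finite in number. We obtain the following annihilator.

\begin{theoi}\label{th1}
Let $J$ be the product, in any order, of the augmentation ideals of the
groups $K_V$ with $\dim V\le j$. Then $J^2\,H_j(Y_r)=0$ for every $r$.
\end{theoi}

\item[Step 2]
Theorem \ref{th1} allows us to test the homology of the $Y_r$ on its
coinvariants under the groups $K_V$. We compute these in terms of Lie
algebra homology.
\end{description}

The outcome is the following criterion.

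\begin{theoi}\label{th2}
For $m\ge1$, the following are equivalent: $G$ is of type $C_m$; $G$ is of
type $CP_m$; condition $(\star_m)$ holds.
\end{theoi}

Now let $\mathbf G$ be a linear algebraic group over a number field
$\Bbbk$, let $S$ be a finite set of places containing the archimedean ones,
and let $\Gamma$ be an $S$-arithmetic subgroup of $\mathbf G$. For a finite
place $\nu\in S$ above $p$, choose a maximal $\Bbbk_\nu$-split connected
soluble subgroup $\mathbf U_\nu\rtimes\mathbf T_\nu$ of $\mathbf G$, where
$\mathbf U_\nu$ is unipotent and $\mathbf T_\nu$ is a torus. Let $W_i^\nu$
be the set of characters of $\mathbf T_\nu$ occurring in the $i$-th
homology, over $\Bbbk_\nu$, of the direct sum of $[\Bbbk_\nu:\Q_p]$ copies
of $\gu_\nu=\operatorname{Lie}\mathbf U_\nu$.

\begin{theoi}\label{th3}
For $m\ge1$, the following are equivalent: $\Gamma$ is of type $F_m$;
$\Gamma$ is of type $FP_m$; for every finite $\nu\in S$, the sets $W_i^\nu$
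satisfy $(\star_m)$.
\end{theoi}

Lastly, let $\Gamma$ be a finitely generated soluble subgroup of
$GL_n(\Q)$. Every finitely generated torsion-free soluble group of finite
Pr\"ufer rank is of this kind (see \cite{LR}). After passing to a subgroup
of finite index, the Zariski closure of $\Gamma$ is a connected group
$\mathbf U\rtimes\mathbf T$, and the projection $Q$ of $\Gamma$ to
$\mathbf T(\Q)$ is free abelian. Let $\gn_p$ be the subalgebra of
$\operatorname{Lie}\mathbf U\otimes\Q_p$ generated by the weight spaces of
non zero weight. It is zero for almost all $p$.

\begin{theoi}\label{th4}
For $m\ge1$, the following are equivalent: $\Gamma$ is of type $F_m$;
$\Gamma$ is of type $FP_m$; the algebra $\bigoplus_p\gn_p$ satisfies
$(\star_m)$.
\end{theoi}

Two features of these results deserve mention.
\begin{itemize}
\item There is no restriction on $m$, on the nilpotency class or on the
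primes, and the criterion is a finite computation in linear algebra.
\item Abels' two conditions have obvious extensions, namely the cases $i=1$
and $k=0$ of $(\star_m)$. These do not suffice for $m=3$ (remark
\ref{rem:mixed}).
\end{itemize}

Some ideas are borrowed. The complexes $Y_r$ are close to those of
\cite{Aa}. The induction through a normal subgroup of codimension one is
modelled on Kirillov's orbit method, and the groups $K_V$ are those of the
Mautner phenomenon. The passage from $CP_m$ to $C_m$ relies on the known
case $m=2$.

Section 1 gathers the tools. Sections 2 and 3 carry out the two steps, and
section 4 contains the applications to discrete groups.

\section{Recalls and preparatory results}

\subsection{Compactness properties}\label{ss:comp}

A direct system of modules $M_\bullet=(M_r)_{r\ge1}$ is called
\emph{negligible} if for every $r$ the map $M_r\to M_s$ is zero for some
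$s\ge r$. We use the following known facts about $\sigma$-compact locally
compact groups.

\begin{itemize}
\item[(A)] (\cite{AT}) For discrete groups, $C_m$ and $CP_m$ are $F_m$ and
$FP_m$. Types $C_1$ and $CP_1$ both mean compact generation, and $C_2$
means compact presentability. For $m\ge2$, type $C_m$ is the conjunction of
$C_2$ and $CP_m$. A group and a closed cocompact subgroup have the same
types.
\item[(B)] (Brown's criterion, \cite{Br}, \cite{AT}, \cite{CC}) Let a
totally disconnected group act on a contractible CW-complex which is the
union of invariant subcomplexes $X_1\subset X_2\subset\cdots$, each having
finitely many orbits of cells. Suppose that the cell stabilizers are
compact and open, or that the group is discrete and they are of type
$F_\infty$. Then the group is of type $CP_m$ if and only if
$\Ht_j(X_\bullet)$ is negligible for all $j<m$. The same holds for $C_m$,
with homotopy in place of homology.
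\item[(C)] (\cite{Ab}, \cite{CT}) If $(\star_2)$ holds, then $G=N\rtimes Q$
is compactly presented.
\end{itemize}

\subsection{Modules governed by normal subgroups}

By a subalgebra or an ideal of $\gn$ we mean a direct sum of
$\Q_p$-subalgebras or ideals of the $\gn_p$. The corresponding subgroups of
$N$ are called \emph{algebraic} and are denoted by the matching capital
letter. They are uniquely divisible. Ideals give normal subgroups, and a
sum of ideals gives the product of these subgroups.

If $v\in V$ and $w\notin V$, then $v+w\notin V$. This is why $K_V$ is
normal. We write $K_V(N)$ when the group has to be specified, and we set
\[\K_j=\{K_V;\ \dim V\le j\},\qquad \K_{-1}=\emptyset.\]

For a subgroup $K$, let $I(K)$ be the augmentation ideal of $\Z K$, and let
$H_K=H/I(K)H$ be the coinvariants of a module $H$. An $N$-module is
\emph{smooth} if all its elements have open stabilizer.

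\begin{defin*}
Let $\K$ be a finite set of normal algebraic subgroups. An $N$-module is
\emph{governed by $\K$} if it is annihilated by a product
$I(K_1)\cdots I(K_n)$ with all $K_t\in\K$, repetitions being allowed.
Equivalently, it has a finite filtration by submodules such that on each
factor some member of $\K$ acts trivially.
\end{defin*}

Only the zero module is governed by $\emptyset$. The property passes to
subquotients and extensions. Hence a module governed by each of finitely
many sets has a finite filtration on each factor of which some member of
every set acts trivially. We call this a \emph{common refinement}.

\begin{lem}\label{lem:unif}
Let $J$ be the product, in any order, of the $I(K)$ for $K\in\K$. A smooth
module governed by $\K$ is annihilated by $J^2$. In particular, direct sums
and direct limits of such modules are governed by $\K$.
\end{lem}

\begin{proof}
Let $H$ be smooth, and suppose first that $H$ is either a torsion group or
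a $\Q$-vector space. We claim that $I(K)H=I(K)^2H$ for every normal
algebraic $K$. Modulo $I(K)^2H$, the element $(g-1)h$ is additive in
$g\in K$ and in $h\in H$. If $nh=0$, write $g=g_1^n$; then
$(g-1)h\equiv(g_1-1)nh=0$. If $H$ is a $\Q$-vector space, smoothness gives
$n\ge1$ with $g^nh=h$; then $(g-1)h\equiv(g^n-1)(h/n)=0$. This proves the
claim.

For $g\in K$ and $g'\in K'$ we have $gg'-g'g\in I(K\cap K')\Z N$. By the
claim for $K\cap K'$,
\[I(K)I(K')H\subset I(K')I(K)H+I(K\cap K')^2H=I(K')I(K)H.\]
So on modules of these two kinds the operations $H\mapsto I(K)H$ are
idempotent and commute. If such a module is governed by $\K$, it is
therefore annihilated by $J$.

In general, apply this to $H\otimes\Q$ to see that $JH$ is torsion, and
then apply it to $JH$.
\end{proof}

We say that a direct system $M_\bullet$ of $N$-modules has \emph{level
$\le j$} if $(JM_r)_r$ is negligible for some product
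$J=I(K_1)\cdots I(K_n)$ with $n\ge0$ and all $K_t\in\K_j$. Level $\le-1$
means negligible. Systems of level $\le j$ are stable under subsystems,
quotients and extensions.

\begin{lem}\label{lem:nak}
If $M_\bullet$ has level $\le j$ and $(M_\bullet)_K$ is negligible for all
$K\in\K_j$, then $M_\bullet$ is negligible.
\end{lem}

\begin{proof}
The module $M_r$ maps into $I(K_1)M_{r_1}$ for some $r_1$, then into
$I(K_1)I(K_2)M_{r_2}$ for some $r_2$, and so on. It thus maps into some
$JM_{r_n}$, and later to zero.
\end{proof}

\subsection{Cellular sheaves}

An \emph{arrangement} is a locally finite set of affine hyperplanes of $E$
whose cells are bounded. A \emph{cellular sheaf} $F$ assigns to each cell
$\sigma$ of some arrangement an abelian group $F(\sigma)$, with compatible
maps $F(\sigma)\to F(\tau)$ for $\sigma\subset\bar\tau$. It is the same
thing as a sheaf on $E$ which is constant on the cells, and we write $F(u)$
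for the stalk at $u$. Let $C_*(F)$ be the complex
\[C_j(F)=\bigoplus_{\operatorname{codim}\sigma=j}F(\sigma),\]
with the usual incidence signs. Its homology is
\[H_j(F)=H_c^{d-j}(E,F),\]
so it does not change when the arrangement is refined. The functor $C_*$ is
exact and commutes with direct limits.

A \emph{polyhedron} is a non empty set $P\subset E$ given by finitely many
inequalities $\ell_t(u)\le c_t$, with $\ell_t\in E^*$. The span $V_P$ of
the $\ell_t$ depends only on $P$. We denote by $F_P$ the quotient of $F$
which is equal to $F$ on $P$ and to zero elsewhere.

Let $e\in E$. We say that $F$ \emph{dies along $e$} if the following two
conditions hold. First, for every $u$, the map $F(u)\to F(u-\varepsilon e)$
is bijective for small $\varepsilon>0$; this makes $(F(u+te))_{t\in\R}$ a
direct system. Second, all these systems have limit zero as $t\to+\infty$.

\begin{lem}\label{lem:dies}
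\begin{itemize}
\item[(a)] If $F$ dies along some $e$, then $H_*(F)=0$.
\item[(b)] For a polyhedron $P$, we have $H_j(\Z_P)=0$ unless
$j=\dim V_P$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We may assume $e\ne0$. On a line of direction $e$, the complex
computing $H_c^*$ is the telescope of a direct system with limit zero, so
it is acyclic. By base change, $R\pi_!F=0$ for the projection
$\pi:E\to E/\R e$.

(b) This is clear if $P$ is the product of a polytope and a vector space,
the latter being of dimension $d-\dim V_P$. Otherwise there is a vector $e$
such that $-e$ lies in the recession cone of $P$ and $e$ does not. Then
$\Z_P$ dies along $e$.
\end{proof}

\subsection{The complexes $Y_r$}\label{ss:Y}

All norms are ultrametric. A norm on a finite dimensional $\Q_p$-vector
space has an orthogonal basis, so its non zero values form finitely many
classes modulo $p^{\Z}$.

On a weight space $B_w$ there is a norm with $\|qb\|=e^{w(q)}\|b\|$ for all
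$q\in Q$; we call such a norm \emph{adapted}. Indeed, the powers of a
unipotent $p$-adic matrix are bounded. So, for any norm $\|\cdot\|_0$, the
number $\sup_qe^{-w(q)}\|qb\|_0$ is finite, and this defines an adapted
norm.

Choose adapted norms on the weight spaces $\gn_{p,w}$ of the $\gn_p$, and a
constant $A$ such that $\|[x,y]\|\le A\|x\|\|y\|$ for homogeneous $x,y$.
Let $\gamma_1\gn\supset\cdots\supset\gamma_c\gn$ be the non zero terms of
the lower central series. Let $0<\varepsilon\le1$ be such that
$\varepsilon|a|_p\le1$ for all $p\in\Pi$ and all coefficients $a$ of the
Campbell--Hausdorff formula up to degree $c$. For each $p$, choose
successively $t_1,\ldots,t_c\in p^{\Z}$, with $t_1$ as small as we like and
$At_{i+j}\le\varepsilon t_it_j$. On $\gn_{p,w}$ put
\[\|x\|'=\min\Big\{\max_it_i\|x_i\|;\ x=\sum_ix_i,\
x_i\in\gamma_i\gn\cap\gn_{p,w}\Big\}.\]
This is an adapted norm whose values are among those of $\|\cdot\|$. It
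satisfies $\|x\|'\le t_1\|x\|$ and
$\|[x,y]\|'\le\varepsilon\|x\|'\|y\|'$.

Fix a sequence $\|\cdot\|_r$ of such norms which decreases to zero, and set
\begin{equation}\label{eq:omega}
\Omega_r(u)=\{x\in\gn;\ \|x_{p,w}\|_r<e^{w(u)}\text{ for all }p,w\}.
\end{equation}
By the choice of $\varepsilon$, this is a compact open subgroup of $N$.
These subgroups increase with $r$, their union is $N$, and
$q\,\Omega_r(u)=\Omega_r(u+q)$ for $q\in Q$.

The hyperplanes $w(u)=\log\|x\|$, for $w\ne0$ and $0\ne x\in\gn_{p,w}$,
form a $Q$-invariant arrangement once we add the integral translates of the
coordinate hyperplanes. Every $\Omega_r$ is constant on its cells, and
$\Omega_r(\sigma)\subset\Omega_r(\tau)$ if $\sigma\subset\bar\tau$. We
obtain cellular sheaves of smooth $N$-modules
\[F_r(u)=\Z[N/\Omega_r(u)].\]

Let $Y_r$ be the realization of the set of pairs
$(\sigma,x\Omega_r(\sigma))$, ordered by
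$(\sigma,x\Omega_r(\sigma))\le(\tau,x\Omega_r(\tau))$ for
$\sigma\subset\bar\tau$. The elements above a given pair form a copy of the
cell dual to $\sigma$. So $Y_r$ is a CW-complex with chain complex
$C_*(F_r)$, and
\[H_j(Y_r)=H_j(F_r).\]
The group $G$ acts on $Y_r$ with compact open stabilizers and finitely many
orbits of cells. The direct limit of the simplicial maps $Y_r\to Y_{r+1}$
is $E$, so their mapping telescope is contractible. By (B),
\begin{equation}\label{eq:brown}
G\text{ is of type }CP_m\iff
\Ht_j(Y_\bullet)\text{ is negligible for all }j<m.
\end{equation}

\section{Proof of theorem \ref{th1}}

The action of $Q$ plays no role in this section. By a \emph{normed group}
we mean a group $N$ as above, with a grading of each Lie algebra $\gn_p$ by
$E^*$ and with norms on the $\gn_{p,w}$, such that the sets $\Omega(u)$
defined as in \eqref{eq:omega} are subgroups. Graded subalgebras and
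quotients by graded ideals are again normed groups. Their subgroups
$\Omega(u)$ are the intersections with, or the images of, those of $N$.

Put $F^N(u)=\Z[N/\Omega(u)]$. For a polyhedron $P$, let $\V(P,j)$ be the
set of subspaces $V\supset V_P$ of dimension at most $j$. In view of lemma
\ref{lem:unif}, theorem \ref{th1} is the case $P=E$ of the following
statement.

\begin{theobis*}
For every normed group $N$, every polyhedron $P$ and every $j$, the module
$H_j(F^N_P)$ is governed by $\{K_V(N);\ V\in\V(P,j)\}$.
\end{theobis*}

We argue by induction on $\dim\gn=\sum_p\dim\gn_p$. The next lemma removes
one variable.

\begin{lem}\label{lem:key}
Let $\gm\supset[\gn,\gn]$ be a graded ideal of codimension one, and assume
that theorem 1 bis holds for $M$. Let $\gl_V$ be the ideal of $\gn$
generated by the $\gm_w$ with $w\notin V$. Then $H_j(F^N_P)$ is governed by
$\{L_V;\ V\in\V(P,j)\}$.
\end{lem}

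We first show how the theorem follows.

\begin{proof}[Proof of theorem 1 bis]
Choose a homogeneous basis of each $\gn_p/[\gn_p,\gn_p]$, and let
$x_1,\ldots,x_g$ be the weights of all these basis vectors. Every weight of
$\gn$ is a non empty sum of some $x_i$, with repetitions.

Suppose first that $x_1,\ldots,x_g$ are linearly independent modulo $V_P$.
This includes the case $N=1$. There is a vector $e$ on which $V_P$ vanishes
and such that $x_i(e)=1$ for all $i$. All the weights of $\gn$ are positive
on $e$, so the kernel of $F^N_P\to\Z_P$ dies along $e$. By lemma
\ref{lem:dies}, $H_j(F^N_P)=H_j(\Z_P)$. This module has trivial action, and
it is zero unless $V_P\in\V(P,j)$. The theorem holds in this case.

Suppose now that $x_1,\ldots,x_g$ are dependent modulo $V_P$. Let $\gm^i$
be the kernel of the $i$-th coordinate on $\gn/[\gn,\gn]$. Apply lemma
\ref{lem:key} to each $\gm^i$ and take a common refinement. For a given
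factor, we get $V_1,\ldots,V_g\in\V(P,j)$ and a graded ideal $\gl$ such
that $L$ acts trivially on the factor and
\begin{equation}\label{eq:wts}
\text{all the weights of }(\gm^i+\gl)/\gl\text{ lie in }V_i
\qquad(i=1,\ldots,g).
\end{equation}
It is enough to show that $K_{V_i}(N)\subset L$ for some $i$.

If this fails, then for every $i$ the algebra $\gn/\gl$ has a weight
outside $V_i$. By \eqref{eq:wts}, this forces $\gl\subset\gm^i$ and
$x_i\notin V_i$. Hence $\gl\subset\bigcap_i\gm^i=[\gn,\gn]$. The $x_k$ with
$k\ne i$ are then weights of $\gm^i/\gl$, so they lie in $V_i$. As
$V_i\supset V_P$, no $x_i$ is a combination of the others modulo $V_P$.
This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:key}]
Write $\gm=\ker\phi$, where $\phi:\gn\to\Q_p$ is homogeneous. Choose a
homogeneous $\xi\in\gn_p$ with $\phi(\xi)=1$, and let $x$ be its weight.
For $a\in\Q_p$, let $g_a$ be the element $a\xi$ of $N$. The map $\phi$ is a
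group homomorphism, and there is $\kappa>0$ such that
\[\phi(\Omega(u))=\{a\in\Q_p;\ \kappa|a|_p<e^{x(u)}\}
\quad\text{for all }u.\]

\begin{aff*}
For every $a\in\Q_p$, the $M$-module $H_j(F^N_P)$ is governed by
\[\K^a=\{g_aK_V(M)g_a^{-1};\ V\in\V(P,j)\}.\]
\end{aff*}

For $b\in\Q_p$, let $F^b(u)\subset F^N(u)$ be spanned by the cosets
contained in $g_bM\Omega(u)$. This is a subsheaf of $M$-modules. It is
isomorphic to $F^M$, the action being twisted by conjugation by $g_b$. The
group $F^b(u)$ depends only on the class of $b$ modulo $\phi(\Omega(u))$,
and $F^N(u)$ is the direct sum of the $F^b(u)$ over these classes.

Choose a dense sequence of distinct elements $a_0,a_1,\ldots$ of $\Q_p$
with $a_0=a$. Call $g_{a_n}$ \emph{standard at $u$} if $a_n$ is the first
term of the sequence in its class modulo $\phi(\Omega(u))$. The monomial
$g_{a_0}$ is standard everywhere. For $n\ge1$, the monomial $g_{a_n}$ is
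standard exactly on
\[D_n=\Big\{u;\ x(u)\le\log\big(\kappa\min_{t<n}|a_n-a_t|_p\big)\Big\}.\]
So the subsheaves $F^{\le n}=F^{a_0}+\cdots+F^{a_n}$ have union $F^N$, and
\[F^{\le0}=F^a,\qquad F^{\le n}/F^{\le n-1}=(F^{a_n})_{D_n}\quad(n\ge1).\]

By hypothesis, $H_j(F^a_P)$ is governed by $\K^a$. Let $n\ge1$ be such that
$P\cap D_n\ne\emptyset$. Then $V_{P\cap D_n}=V_P+\R x$. Thus
$H_j(F^{a_n}_{P\cap D_n})$ is governed by the groups
$g_{a_n}K_V(M)g_{a_n}^{-1}$ with $V\in\V(P,j)$ and $x\in V$. For such a $V$
we have $K_V(M)=K_V(N)$, which is normal in $N$. These groups therefore
belong to $\K^a$.

By the long exact sequences, every $H_j(F^{\le n}_P)$ is governed by
$\K^a$. By lemma \ref{lem:unif}, so is the direct limit $H_j(F^N_P)$. This
proves the claim.

We now vary the first monomial. Let $c$ be the nilpotency class of $\gn$,
and let $h$ be the number of distinct groups $K_V(M)$. Apply the claim to
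$a=1,\ldots,ch$ and take a common refinement. For each factor, there are a
subspace $V\in\V(P,j)$ and $c$ distinct integers $a$ such that
$g_aK_V(M)g_a^{-1}$ acts trivially. Let $\gk$ be the Lie algebra of
$K_V(M)$. Since $(\ad\xi)^c=0$, the Vandermonde determinant shows that the
product of these $c$ normal subgroups of $M$ has Lie algebra
\[\sum_a\exp(a\ad\xi)\,\gk=\sum_{t=0}^{c-1}(\ad\xi)^t\,\gk=\gl_V.\]
So $H_j(F^N_P)$ is annihilated by a product of ideals $I(L_V)$ with
$V\in\V(P,j)$, as required.
\end{proof}

\section{Proof of theorem \ref{th2}}

We return to the group $G=N\rtimes Q$. In paragraphs 3.1 and 3.2, $\gk$ is
a $Q$-stable ideal of $\gn$ such that $\nb=\gn/\gk$ is \emph{contracting},
which means that some vector of $E$ makes all the weights of $\nb$
positive. We denote by $C$ the convex cone generated by these weights, with
$C=\{0\}$ if $\nb=0$. We put $\Nb=N/K$, we let $\Ob_r(u)$ be the image of
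$\Omega_r(u)$ in $\Nb$, and we set $\Fb_r(u)=\Z[\Nb/\Ob_r(u)]$. Modules
over $\Nb$ are regarded as $N$-modules. Note that $K_V(\Nb)$ is the image
of $K_V(N)$.

\subsection{Control of the coinvariants}

A \emph{representation} is a sum $B=\bigoplus_pB_p$ of finite dimensional
$\Q_p$-linear representations of $\Nb\rtimes Q$ on which $\Nb$ acts
unipotently. It is \emph{elementary} if it is non zero, involves one prime
and one weight, and $\Nb$ acts trivially. Every representation has a finite
filtration with elementary factors. The main example is
$H_i(\gk)=\bigoplus_pH_i(\gk_p)$.

A \emph{system of lattices} in $B$ consists of compact open subgroups
$\Lambda_r(u)$, stable under $\Ob_r(u)$, with the following properties. For
each $r$, they form a cellular subsheaf of the constant sheaf $B$, for a
$Q$-invariant arrangement, and $q\Lambda_r(u)=\Lambda_r(u+q)$. For each
$u$, they increase with $r$ and have union $B$. Given such a system, we
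define the direct system
\[\Phi_j(B)=\Big(H_j\big(\Ind_{\Ob_r}^{\Nb}B/\Lambda_r\big)\Big)_{r\ge1}.\]

There are finitely many $Q$-orbits of cells. So, for two systems of
lattices, each $\Lambda_r$ is contained in some $\Lambda'_s$ and
conversely. It follows that the property ``$\Phi_j(B)$ has level $\le k$''
does not depend on the system. A system of lattices induces one on every
subquotient of $B$, and a short exact sequence of representations then
gives a long exact sequence of the $\Phi_j$.

Homology of groups is that of the underlying abstract groups, unless the
contrary is stated.

\begin{lem}\label{lem:lazard}
Let $U=\prod_pU_p$ be a compact open subgroup of $K$, and let $i\ge1$.
There is an exact sequence
\[0\to H_i(\gk)/\Lambda(U)\to H_i(K,U;\Z)\to T(U)\to0,\]
where $\Lambda(U)$ is a compact open subgroup and $T(U)$ is finite. It is
natural for inclusions $U\subset U'$ and for continuous automorphisms of
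$K$.
\end{lem}

\begin{proof}
The nilpotent group $K$ is uniquely divisible, and each of its elements has
a power in $U$. So it is the rationalization of $U$, and
$\Ht_*(K;\Z)=\Ht_*(U;\Z)\otimes\Q$ by \cite{HMR}. Hence $H_*(K,U;\Q)=0$ and
$\Ht_*(K;\Q/\Z)=0$, which gives
\[H_i(K,U;\Z)\cong H_{i+1}(K,U;\Q/\Z)\cong H_i(U;\Q/\Z).\]

The group $U_p$ has a central series with factors isomorphic to $\Z_p$, and
$H_*(\Z_p;\Z/n)$ is the exterior algebra on $\Z_p/n\Z_p$. By the
Hochschild--Serre spectral sequence, $\Ht_*(U_p;\Z/n)$ is zero when $n$ is
prime to $p$, and agrees with continuous homology when $n$ is a power of
$p$. Thus $H_i(U;\Q/\Z)=\bigoplus_pH_i(U_p;\Q_p/\Z_p)$, and universal
coefficients give
\[0\to H_i^{\mathrm{cont}}(U_p;\Z_p)\otimes\Q_p/\Z_p\to H_i(U_p;\Q_p/\Z_p)
\to H_{i-1}^{\mathrm{cont}}(U_p;\Z_p)_{\mathrm{tors}}\to0.\]
The modules $H_i^{\mathrm{cont}}(U_p;\Z_p)$ are finitely generated over
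$\Z_p$. By Lazard's comparison theorem \cite[V.2.4.10]{La}, there is a
natural isomorphism
$H_i^{\mathrm{cont}}(U_p;\Z_p)\otimes\Q\cong H_i(\gk_p)$, because $U_p$
acts trivially on $H_i(\gk_p)$. We take for $\Lambda(U)$ the sum of the
images of the $H_i^{\mathrm{cont}}(U_p;\Z_p)$.
\end{proof}

Take $U=K\cap\Omega_r(u)$. The direct limit over $r$ of $H_i(K,U;\Z)$ is
zero, and so are the limits of the two outer terms. Hence the groups
$\Lambda(K\cap\Omega_r(u))$ form a system of lattices in $H_i(\gk)$.
Moreover, the groups $T(K\cap\Omega_r(u))$ are finite and there are
finitely many orbits of cells. So for each $r$ there is an $s$ such that
\begin{equation}\label{eq:T}
T(K\cap\Omega_r(u))\to T(K\cap\Omega_s(u))\quad\text{is zero for all }u.
\end{equation}

We write $\approx$ between two direct systems if they are related by a
morphism with negligible kernel and cokernel.

\begin{prop}\label{prop:ss}
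Let $m\ge1$ and assume that $\Ht_j(Y_\bullet)$ is negligible for $j<m-1$.
There is a first quadrant homological spectral sequence of direct systems
of $\Nb$-modules, with
\[\E^2_{j,i-1}\approx\Phi_j(H_i(\gk))\qquad(j\ge0,\ i\ge1),\]
whose abutment in degree $m-1$ is $\approx\Ht_{m-1}(Y_\bullet)_K$.
\end{prop}

\begin{proof}
As $\nb$ is contracting, the kernel of $\Fb_r\to\Z$ dies along some vector.
So $H_*(\Fb_r)$ is $\Z$, placed in degree $0$. If $F'_r$ is the kernel of
$F_r\to\Fb_r$, we get $H_*(F'_r)=\Ht_*(Y_r)$.

Let $R_*$ be a free resolution of $\Z$ over $\Z N$. Consider the two
spectral sequences of the double complex of $\Nb$-modules
$(R_*\otimes C_*(F'_r))_K$. One has second page $H_a(K;\Ht_b(Y_r))$. Its
rows $b<m-1$ are negligible, which gives the assertion on the abutment.

The other one is $\E$. Its term $\E^2_{j,i-1}$ is the $j$-th homology of
the sheaf $u\mapsto H_{i-1}(K;F'_r(u))$. Write $\Omega=\Omega_r(u)$. The
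module $F'_r(u)$ is induced from the $K\Omega$-module
$\ker(\Z[K/K\cap\Omega]\to\Z)$. Therefore
\[H_{i-1}(K;F'_r(u))=\Ind_{\Ob_r(u)}^{\Nb}H_i(K,K\cap\Omega;\Z),\]
naturally in $u$ and $r$. We conclude by lemma \ref{lem:lazard} and
\eqref{eq:T}.
\end{proof}

\subsection{Control of the weights}

\begin{prop}\label{prop:phi}
Let $B$ be a representation endowed with a system of lattices.
\begin{itemize}
\item[(a)] If $B$ has no weight in $-C$, then every $\Phi_j(B)$ is
negligible.
\item[(b)] For every $j$, the system $\Phi_j(B)$ has level $\le j$.
\item[(c)] Suppose that $\nb$ is abelian and that its distinct weights
$v_1,\ldots,v_k$ are linearly independent. Suppose that $B$ has an
elementary quotient of weight $w=-\sum\lambda_lv_l$, with all
$\lambda_l>0$. Then $\Phi_k(B)$ does not have level $\le k-1$.
\end{itemize}
\end{prop}

\begin{proof}
By the long exact sequences, we may assume in (a) and (b) that $B$ is
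elementary. The same holds in (c) once (b) is known, since $\Phi_{k-1}$ of
the kernel of the quotient map has level $\le k-1$. So let $B$ be
elementary, with prime $p$ and weight $w$. We choose an adapted norm and
the lattices
\[\Lambda_r(u)=\{b\in B;\ \|b\|<p^re^{w(u)}\}.\]
The sheaf to be studied is $\Fb_r\otimes B/\Lambda_r$.

(a) Since $-w\notin C$, there is a vector $e$ on which $C$ is non negative
and such that $w(e)>0$. The sheaf dies along $e$.

(b) By means of an orthogonal basis, $B/\Lambda_r$ is a direct sum of
sheaves $\Q_pb/(\Q_pb\cap\Lambda_r)$. For $n\in\Z$, put
$D_n=\{u;\ p^nb\notin\Lambda_r(u)\}$. This set is a polyhedron or is empty,
and $D_{n+1}\subset D_n$. Let $\delta_n$ be the generator of $\Z_{D_n}$.
There is an exact sequence
\[0\to\bigoplus_{n\in\Z}\Z_{D_n}\to\bigoplus_{n\in\Z}\Z_{D_n}
\to\Q_pb/(\Q_pb\cap\Lambda_r)\to0,\]
with maps $\delta_n\mapsto p\delta_n-\delta_{n+1}$ and
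$\delta_n\mapsto p^nb$. Indeed, on each stalk it is the usual presentation
of the Pr\"ufer group. It remains exact after tensoring with $\Fb_r$, whose
stalks are free.

So $H_j(\Fb_r\otimes B/\Lambda_r)$ is an extension of subquotients of
direct sums of modules $H_j((\Fb_r)_{D_n})$ and $H_{j-1}((\Fb_r)_{D_n})$.
By theorem 1 bis and lemma \ref{lem:unif}, it is annihilated by a product
of augmentation ideals of members of $\K_j$, and this product does not
depend on $r$.

(c) The sheaf is the inverse image of a sheaf on $\R^k$ under
$(v_1,\ldots,v_k):E\to\R^k$. Its $k$-th homology is therefore the group of
compactly supported sections of the latter sheaf.

Write $\Nb=X_1\times\cdots\times X_k$, where $X_l$ has weight $v_l$. For
$g_l\in X_l$ and $b\in B$, consider the section
\[\theta=(g_1-1)\cdots(g_k-1)\otimes b.\]
It vanishes wherever one of $v_1,\ldots,v_k,w$ is large enough. As all the
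$\lambda_l$ are positive, its support in $\R^k$ is compact. So $\theta$
belongs to the first term of the system $\Phi_k(B)$.

Let $J=I(K_1)\cdots I(K_n)$ with all $K_t\in\K_{k-1}$, and let $r\ge1$. The
image of $K_t$ in $\Nb$ contains some $X_{l(t)}$. Choose
$g_l\notin\Ob_r(0)$ for every $l$. The element
\[\alpha=\prod_{t=1}^n(g_{l(t)}-1)\prod_{l=1}^k(g_l-1)
\in\Z[\Nb/\Ob_r(0)]\]
is not zero, because some complex character of $\Nb/\Ob_r(0)$ is non
trivial on every $g_l$. Choose $b$ so that its order in $B/\Lambda_r(0)$
exceeds the absolute values of the coefficients of $\alpha$. Then
$\alpha\otimes b\ne0$, so $J\theta$ has non zero image in the $r$-th term
of $\Phi_k(B)$. Since $J$ and $r$ were arbitrary, (c) follows.
\end{proof}

It remains to pass from the weights of $H_*(\gk)$ to those of $H_*(\gn)$.

\begin{lem}\label{lem:weights}
The least $i\ge1$ such that $H_i(\gk)$ has a weight in $-C$ is equal to the
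least $i\ge1$ such that $H_i(\gn)$ has a weight in $-C$ (both may be
infinite). For this $i$, if it is finite, and for $w\in-C$, we have
$H_i(\gn)_w=H_0(\nb;H_i(\gk))_w$.
\end{lem}

\begin{proof}
Let $i$ be the first of the two numbers. For each $p$, consider the
Hochschild--Serre spectral sequence
$H_a(\nb_p;H_b(\gk_p))\Rightarrow H_{a+b}(\gn_p)$, and keep only the
weights in $-C$. A weight of the term $(a,b)$ is the sum of a weight $w'$
of $H_b(\gk_p)$ and of $a$ weights of $\nb$. If this sum is in $-C$, so is
$w'$. For $b=0$ and $a>0$ the sum is never in $-C$, because $\nb$ is
contracting.

So the rows $b<i$ vanish, except for the term $(0,0)$. It follows that
$H_{i'}(\gn)$ has no weight in $-C$ for $1\le i'<i$, and that the last
formula of the lemma holds.

Suppose that $i$ is finite, and let $e$ be a vector on which all the
weights of $\nb$ are positive. Among the weights of $H_i(\gk)$ lying in
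$-C$, choose $w$ with $w(e)$ minimal. If $v$ is a weight of $\nb$, then
$w-v$ lies in $-C$, so it is not a weight of $H_i(\gk)$. Thus
$H_0(\nb;H_i(\gk))_w=H_i(\gk)_w\ne0$.
\end{proof}

\subsection{End of the proof}

By (A) and (C), it suffices to prove that $CP_m$ is equivalent to
$(\star_m)$. We use \eqref{eq:brown} and induction on $m$, both conditions
being empty for $m=0$. In either direction we may thus assume that
$(\star_{m-1})$ holds and that $\Ht_j(Y_\bullet)$ is negligible for
$j<m-1$. Put $M_\bullet=\Ht_{m-1}(Y_\bullet)$.

\begin{proof}[Proof that $(\star_m)$ is sufficient]
By theorem \ref{th1}, $M_\bullet$ has level $\le m-1$. By lemma
\ref{lem:nak}, it is enough to prove the following, which we do by
induction on $k$.

\begin{aff*}
For $0\le k\le m-1$ and $K\in\K_k$, the system $(M_\bullet)_K$ is
negligible.
\end{aff*}

Write $K=K_V$ with $\dim V\le k$. The weights of $\nb=\gn/\gk$ are non
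empty sums of elements of $W_1\cap V$. If $0$ were in the convex hull of
$W_1\cap V$, then by Carath\'eodory's theorem it would be in the convex
hull of at most $k+1\le m$ elements of $W_1$. This is excluded by
$(\star_m)$, so $\nb$ is contracting.

Likewise, every element of $C$ is a non negative combination of at most $k$
elements of $W_1$. By $(\star_m)$, the space $H_i(\gn)$ has no weight in
$-C$ for $1\le i\le m-k$. By lemma \ref{lem:weights}, the same is true of
$H_i(\gk)$.

Consider the terms $\E^2_{j,i-1}$ with $i+j=m$ in proposition
\ref{prop:ss}. Those with $j\ge k$ are negligible by proposition
\ref{prop:phi}(a). The others have level $\le k-1$ by proposition
\ref{prop:phi}(b). Hence $(M_\bullet)_K$ has level $\le k-1$. For
$K'\in\K_{k-1}$, its coinvariants under $K'$ form a quotient of
$(M_\bullet)_{K'}$, which is negligible by induction. Lemma \ref{lem:na k}
gives the claim.
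\end{proof}

\begin{proof}[Proof that $(\star_m)$ is necessary]
Suppose that $M_\bullet$ is negligible and that $(\star_m)$ fails. There is
then a vanishing convex combination of $w\in W_i$ and
$v_1,\ldots,v_k\in W_1$, with $i+k\le m$. By $(\star_{m-1})$, we have
$i+k=m$, all the coefficients are positive, and $-w$ is not in a cone
generated by fewer than $k$ elements of $W_1$. By Carath\'eodory's theorem,
the $v_l$ are linearly independent.

Let $\nb$ be the quotient of $\gn/[\gn,\gn]$ formed by the weight spaces of
weights $v_1,\ldots,v_k$, and let $\gk$ be the kernel of $\gn\to\nb$. The
algebra $\nb$ is contracting, and $C$ is generated by the $v_l$. By
$(\star_{m-1})$, the integer $i$ is the least positive degree in which
$H_*(\gn)$ has a weight in $-C$. Lemma \ref{lem:weights} gives two facts:
\begin{itemize}
\item[(i)] $H_{i'}(\gk)$ has no weight in $-C$ for $1\le i'<i$;
\item[(ii)] $H_i(\gk)$ has an elementary quotient of weight $w$.
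\end{itemize}

Consider the position $(k,i-1)$ in the spectral sequence of proposition
\ref{prop:ss}. It has total degree $m-1$, so $\E^\infty_{k,i-1}$ is
negligible. The incoming differentials start from lower rows, which are
negligible by (i) and proposition \ref{prop:phi}(a). The outgoing
differentials end in columns $j<k$, which have level $\le k-1$ by
proposition \ref{prop:phi}(b). Therefore $\Phi_k(H_i(\gk))$ has level
$\le k-1$. In view of (ii), this contradicts proposition \ref{prop:phi}(c).
\end{proof}

\section{Proof of theorems \ref{th3} and \ref{th4}}

\begin{proof}[Proof of theorem \ref{th3}]
Tiemeyer's local-global principle \cite{Ti} states that $\Gamma$ is of type
$F_m$ (resp.\ $FP_m$) if and only if $\mathbf G(\Bbbk_\nu)$ is of type
$C_m$ (resp.\ $CP_m$) for every finite $\nu\in S$.

Fix such a $\nu$ and a uniformizer $\varpi$ of $\Bbbk_\nu$. The subgroup
$(\mathbf U_\nu\rtimes\mathbf T_\nu)(\Bbbk_\nu)$ is cocompact in
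$\mathbf G(\Bbbk_\nu)$ by \cite[9.3]{BT}. Let $Q$ be the group of
cocharacters of $\mathbf T_\nu$. Evaluation at $\varpi$ embeds it as a
discrete cocompact subgroup of $\mathbf T_\nu(\Bbbk_\nu)$. By (A), we may
replace $\mathbf G(\Bbbk_\nu)$ with $\mathbf U_\nu(\Bbbk_\nu)\rtimes Q$.
Theorem \ref{th2} applies to this group, with $\gn=\gu_\nu$ regarded as a
Lie algebra over $\Q_p$.

The algebra $\gn\otimes_{\Q_p}\overline{\Q}_p$ is the direct sum of the
scalar extensions of $\gu_\nu$ along the $[\Bbbk_\nu:\Q_p]$ embeddings of
$\Bbbk_\nu$. On each summand, a character $\chi$ of $\mathbf T_\nu$ gives
the weight $\chi\log|\varpi|_p$. By the K\"unneth formula,
$W_i=W_i^\nu\log|\varpi|_p$. A common non zero factor does not affect
$(\star_m)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th4}]
Choose a finite set $\Pi$ of primes such that
$\Gamma\subset GL_n(\Z[\Pi^{-1}])$. For $p\notin\Pi$ all the weights are
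zero, so $\gn_p=0$. Put $U=\prod_{p\in\Pi}\mathbf U(\Q_p)$. Then $\Gamma$
embeds in $U\rtimes Q$, and $N=K_{\{0\}}(U)$.

The only possible weight of $U/N$ is zero. By paragraph \ref{ss:Y}, this
group is an increasing union of $Q$-stable compact open subgroups. As
$\Gamma$ is finitely generated, it lies in $G_1=U_1\rtimes Q$, where $U_1$
is the inverse image in $U$ of one of them. The subgroup $N\rtimes Q$ is
cocompact in $G_1$.

\begin{aff*}
The closure $\overline\Gamma$ of $\Gamma$ in $G_1$ contains $N$.
\end{aff*}

The group $[\Gamma,\Gamma]$ is Zariski dense in the derived group
$\mathbf D$ of $\mathbf U\rtimes\mathbf T$, which is unipotent. So it
contains an arithmetic subgroup of $\mathbf D$, and its closure in
$\prod_{p\in\Pi}\mathbf D(\Q_p)$ is open. This product contains $N$, hence
$\overline\Gamma\cap N$ is open in $N$.

Choose $\gamma\in\Gamma$ whose image $q\in Q$ satisfies $w(q)\ne0$ for all
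non zero weights $w$ of $\gn$. Being open and normalized by $\gamma$, the
group $\overline\Gamma\cap N$ contains the subgroups of $N$ contracted by
$\gamma$ and by $\gamma^{-1}$. On $\gn/[\gn,\gn]$, the element $\gamma$ has
the same eigenvalues as $q$, and none of them has absolute value $1$. So
these two subgroups generate $N/[N,N]$. Since $N$ is nilpotent, they
generate $N$, which proves the claim.

As $\Gamma$ maps onto $Q$, the claim shows that $\overline\Gamma$ is
cocompact in $G_1$. Hence $\Gamma$ has finitely many orbits on
$G_1/\Omega$ for every compact open subgroup $\Omega$. The group
$\Gamma\cap\Omega$ consists of matrices of $\mathbf U(\Q)$ with bounded
denominators. It is discrete in $\mathbf U(\R)$, so it is finitely
generated nilpotent, and thus of type $F_\infty$.

Now fix $\Omega$, and exhaust the full simplex on the countable set
$G_1/\Omega$ by subcomplexes with finitely many $G_1$-orbits of simplices.
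Criterion (B) applies to this filtration both for $G_1$ and for $\Gamma$.
So $\Gamma$ is of type $F_m$ (resp.\ $FP_m$) if and only if $G_1$ is of
type $C_m$ (resp.\ $CP_m$). We conclude by (A) and theorem \ref{th2}.
\end{proof}

\begin{rem}\label{rem:mixed}
The cases of $(\star_m)$ with $i\ge2$ and $k\ge1$ cannot be omitted. Let
$\mathbf U$ be the free unipotent group of class $2$ on four generators.
Let $\mathbf T=\{t_1t_2t_3t_4^5=1\}\subset\mathbb G_m^4$ act on the
generators through the coordinate characters $x_1,\ldots,x_4$. Any three of
the $x_l$ are linearly independent. Zero is not a weight of any $H_i$ with
$i\ge1$, since $x_4$ occurs at most four times in a monomial of the
exterior algebra of $\operatorname{Lie}\mathbf U$. However,
$x_1+x_2+x_3=-5x_4$ is a weight of $H_2$. So
$(\mathbf U\rtimes\mathbf T)(\Z[1/p])$ is finitely presented and not of
type $FP_3$.
\end{rem}

\begin{rem}
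Suppose that each $\gn_p$ is the nilradical of a Borel subalgebra of a
split semisimple Lie algebra, and that $Q$ acts through the maximal torus.
By Kostant's theorem \cite{Ko}, a weight of $H_i$ is a positive combination
of at most $i$ simple roots. Condition $(\star_m)$ then says that $0$ is
not in the convex hull of $m$ of the forms $\log|\alpha|_p$, with $\alpha$
simple. This holds for all root systems and all primes. In type $A_n$, with
one prime and $Q$ a cocompact lattice in the kernel of the highest root, it
agrees with the theorem of \cite{AB}: the group is of type $F_{n-1}$ and
not of type $FP_n$.
\end{rem}

\end{document}
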